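\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\fset}{\mathcal F}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lin}{\operatorname{lin}}

\title{Universality and additivity for $f$-vectors of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every convex polytope is projectively equivalent to a face of a polytope whose combinatorial type is determined by its $f$-vector. So the universality phenomena known for face lattices occur already for face numbers. In every sufficiently high dimension, some $f$-vector belongs to a polytope but to no rational polytope. The polytopes with a given $f$-vector can form a space of any finite homotopy type. Recognizing the $f$-vectors of $d$-polytopes with $d+4$ vertices is complete for the existential theory of the reals.

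We also show that on a large scale the $f$-vector sets are simple. In every fixed dimension their limit directions form a convex cone, and all large lattice points well inside this cone are $f$-vectors.
\end{abstract}

\section{Introduction}

The \emph{$f$-vector} $f(P)=(f_0,\dots,f_{d-1})$ of a $d$-polytope $P$ lists how many faces $P$ has in each dimension. (See \cite{Gr,Zbook} for background.) As in \cite{Zadd}, we write $\fset(\mathcal P^d)\subset\Z^d$ for the set of $f$-vectors of all $d$-polytopes.

Face lattices of polytopes are known to be intractable. Perles found a combinatorial type that has no realization with rational coordinates \cite[Sect.~5.5]{Gr}. Mn\"ev~\cite{Mnev} proved that realization spaces of $d$-polytopes with $d+4$ vertices are essentially arbitrary semialgebraic sets, and Richter-Gebert~\cite{RG} did the same for $4$-polytopes.

One might hope that all this disappears on passing to $f$-vectors, since then we may choose among all the types with the given face numbers. For simplicial polytopes it does disappear: their $f$-vectors are characterized by the $g$-Theorem, and they can be recognized in polynomial time~\cite{Nevo}. Our main result shows that for general polytopes it does not.

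Call a polytope \emph{$f$-unique} if every polytope with the same $f$-vector is combinatorially equivalent to it.

\begin{theorem}\label{thm:main}
For every polytope $Q$ and every sufficiently large $d$, there is an $f$-unique $d$-polytope with a face that is projectively equivalent to~$Q$.
\end{theorem}

The construction behind this theorem also yields the following, already for $f_0=d+4$.
\begin{itemize}
\item For all sufficiently large $d$, the set $\fset(\mathcal P^d)$ contains a vector that is not the $f$-vector of a rational polytope. Indeed, an $f$-vector can force any given real algebraic number into the field generated by the vertex coordinates (Corollary~\ref{cor:fields}).
\item The projective equivalence classes of polytopes with a given $f$-vector can form a space with the homotopy type of any finite simplicial complex (Corollary~\ref{cor:homotopy}).
\item With $d$ part of the input, recognizing $f$-vectors is $\exists\R$-complete (Theorem~\ref{thm:ER}). So unless $\mathrm{NP}=\exists\R$, there is no characterization of the $f$-vectors of polytopes by certificates that can be checked in polynomial time.
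\end{itemize}

Ziegler \cite[Sect.~3]{Zicm} asked, for dimension~$4$, whether $f$-vectors can distinguish rational polytopes from polytopes, and polytopes from spheres. Brinkmann \& Ziegler~\cite{BZ} separated polytopes from spheres. As far as we know, rational polytopes had not been separated from polytopes in any dimension, even by flag vectors. Earlier evidence that $f$-vector sets are complicated came from Sj\"oberg \& Ziegler~\cite{SZ}, who showed that for $d\ge6$ they are not the sets of lattice points of semialgebraic sets. Nevo~\cite{Nevo2} reduced divisor and semiprime testing to problems about $f$-vectors in variable dimension.

The second part of this paper concerns the large-scale picture in a fixed dimension. Ziegler~\cite{Zadd} proved that $f$-vectors of $4$-polytopes can be added approximately, and deduced that their limit directions form a convex set. His argument does not extend to $d>4$, and Nevo \cite[Sect.~1.1]{Nevo} lists convexity as open in that range. Here a \emph{limit direction} is a limit of vectors $v/|v|$ with $v\in\fset(\mathcal P^d)$ and $|v|\to\infty$.

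\begin{theorem}\label{thm:cone}
For every $d\ge3$ there is a closed convex cone $C_d\subset\R^d$ of dimension $d-1$ with the following properties.
\begin{enumerate}
\item[\textup{(i)}] The limit directions of $\fset(\mathcal P^d)$ are exactly the unit vectors in $C_d$.
\item[\textup{(ii)}] If $K$ is a closed cone whose nonzero vectors lie in the relative interior of $C_d$, then all but finitely many integer points of $f(\Delta_d)+K$ are $f$-vectors. Here $\Delta_d$ is the $d$-simplex.
\end{enumerate}
Moreover, for $v,w\in\fset(\mathcal P^d)$ the distance from $v+w$ to $\fset(\mathcal P^d)$ is $o(|v+w|)$.
\end{theorem}

Several ingredients of our proofs are classical. Encoding a configuration in a Gale diagram is due to Perles. Using both $b$ and $-b$ for each vector $b$ is due to Lawrence; see Bayer \& Sturmfels~\cite{BS}. For simplicial polytopes, Lee~\cite{Lee} and Welzl~\cite{Welzl} expressed face numbers by counting vectors of a Gale diagram in halfspaces. Storing information in the sizes of parallel classes is a familiar device for Tutte polynomials. The form of Theorem~\ref{thm:main} is modelled on the result of Adiprasito \& Padrol~\cite{AP} that every polytope with algebraic coordinates is a face of a projectively unique polytope. The new step is to force a Lawrence-type structure on a polytope of which nothing is known but its face numbers.

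The paper is organized as follows. In Section~\ref{sec:gale} we split the face polynomial into two parts, each with a geometric meaning in the Gale diagram. Section~\ref{sec:axes} uses one part to force the diagram onto prescribed numbers of opposite rays. Section~\ref{sec:unique} uses the other part to recover the oriented matroid. Section~\ref{sec:complexity} treats the recognition problem, and Section~\ref{sec:additive} proves Theorem~\ref{thm:cone}.

\section{Face numbers from Gale diagrams}\label{sec:gale}

\subsection{Gale diagrams}

A \emph{configuration} is a finite family $B$ of vectors in $\R^r$; repeated vectors and zero vectors are allowed. We write $n=|B|$. A subfamily $S\subseteq B$ is \emph{cyclic} if its nonnegative span is a linear subspace. In particular, the empty family is cyclic. We call $B$ a \emph{Gale diagram} if every open linear halfspace contains at least two of its members.

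We use the following standard facts; see \cite[Sect.~5.4]{Gr} and \cite[Lect.~6]{Zbook}.
\begin{itemize}
\item Gale diagrams, up to linear isomorphisms and positive rescaling of their members, correspond to the $d$-polytopes with $n=d+r+1$ labelled vertices, up to projective equivalence. A polytope with coordinates in a subfield of $\R$ has a Gale diagram over that subfield, and conversely.
\item The complements of the vertex sets of faces are exactly the cyclic subfamilies $S$. The face that belongs to $S$ has dimension $d-|S|+\rk S$.
\item If $D\subseteq B$ is itself a Gale diagram in $\R^r$, then its polytope is an iterated vertex figure of the polytope of~$B$.
\end{itemize}

Throughout, $x$ and $y$ are variables related by $y=1+x$. The \emph{terms} and \emph{exponents} of a polynomial always refer to its expansion in~$y$. Put
\[
Z_j:=\sum_{S\text{ cyclic},\ \rk S=j}x^{|S|}.
\]
For a polytope $P$ with Gale diagram $B$, and with $f_{-1}=f_d=1$, the second fact gives
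\begin{equation}\label{eq:Psi}
\Psi_P:=x^r\sum_{i=-1}^d f_i\,x^{d-i}=\sum_{j=0}^r x^{r-j}Z_j .
\end{equation}
The numbers $n$ and $r$ and the polynomial $\Psi_P$ depend only on the $f$-vector.

\subsection{Splitting the face polynomial}

Let $B$ span $\R^r$. Its members cut the dual space into relatively open cones, the \emph{cells}: two linear functionals lie in the same cell if they have the same signs on $B$. For a cell $\sigma$, let $n(\sigma)$ be the number of $b\in B$ with $u(b)\ge0$, where $u\in\sigma$.

For $S\subseteq B$, the closed cone $C_S:=\{u:u(b)\ge0\text{ for all }b\in S\}$ is a union of cells. It is a linear subspace exactly if $S$ is cyclic. Hence the Euler relation for polyhedral cones reads
\begin{equation}\label{eq:Euler}
\sum_{\sigma\subseteq C_S}(-1)^{\dim\sigma}=
\begin{cases}(-1)^{r-\rk S}&\text{if $S$ is cyclic,}\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Multiplying by $x^{|S|}$ and summing over all $S$, we get
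\begin{equation}\label{eq:cells}
\sum_\sigma(-1)^{\dim\sigma}y^{n(\sigma)}=\sum_{j=0}^r(-1)^{r-j}Z_j .
\end{equation}
Together with \eqref{eq:Psi} this shows that $\Psi_P=y^n+H_B+L_B$, where
\begin{equation}\label{eq:HL}
H_B:=\sum_{\sigma\ne\{0\}}(-1)^{\dim\sigma}y^{n(\sigma)}
\qquad\text{and}\qquad
L_B:=\sum_{j=0}^{r-1}\big(x^{r-j}-(-1)^{r-j}\big)Z_j .
\end{equation}
All nonzero summands of $L_B$ have positive leading coefficients, so
\begin{equation}\label{eq:degL}
\deg L_B=\max\{|S|+r-\rk S:\ S\text{ cyclic},\ \rk S<r\}.
\end{equation}

\begin{example}
Let $r=1$, and let $B$ consist of $a\ge2$ positive and $b\ge2$ negative numbers, so that $P=\Delta_{a-1}\oplus\Delta_{b-1}$. Then $H_B=-y^a-y^b$ and $L_B=y$. This agrees with $\Psi_P=x+(y^a-1)(y^b-1)$.
\end{example}

In general, terms of $H_B$ and $L_B$ may cancel. The next lemma rules this out under a condition that can be read off from the $f$-vector.

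\begin{lemma}\label{lem:split}
Let $B$ be a Gale diagram of $P$, and let $m:=\max_{\sigma\ne\{0\}}n(\sigma)$. Then $m=\deg(\Psi_P-y^n)$. If $3m+1<2n$, then $L_B$ is the sum of the terms of $\Psi_P$ with exponent less than $n-m$. In this case $f(P)$ determines both $L_B$ and $H_B$.
\end{lemma}

\begin{proof}
Let $u\neq0$ be such that $S=\{b\in B:u(b)\ge0\}$ has $m$ members. By maximality, the nonzero functionals that define this same $S$ are exactly those in $C_S\setminus\{0\}$. Since $u$ is positive on some member of $S$, the family $S$ is not cyclic. By \eqref{eq:Euler}, the cells in $C_S\setminus\{0\}$ contribute $-y^m$ to $H_B$. This holds for every such $S$, so $\deg H_B=m$. Also $n(\sigma)+n(-\sigma)\ge n$, so every exponent of $H_B$ is at least $n-m$.

Now take $S$ that attains the maximum in \eqref{eq:degL}. By adding $r-1-\rk S$ members to it we find a hyperplane that contains $w\ge\deg L_B-1$ members. Its two closed halfspaces give $m\ge w+2$ and $2m\ge n+w$. Hence $\deg L_B<m$, which proves the first claim. Moreover $\deg L_B\le 2m-n+1$, and this is less than $n-m$ if $3m+1<2n$.
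\end{proof}

\section{Gale diagrams with heavy and light axes}\label{sec:axes}

An \emph{axis} of a configuration is a line through the origin that carries members on both of its open rays. If these numbers of members are $a$ and $b$, then the axis has \emph{type} $\{a,b\}$, \emph{weight} $a+b$, and \emph{polynomial}
\[
(y^a-1)(y^b-1)\equiv ab\,x^2\pmod{x^3}.
\]
Two members on opposite rays form an \emph{antipodal pair}. If there are no zero vectors, then $Z_0=1$, and $Z_1$ is the sum of the polynomials of all axes.

\subsection{Models}

Fix $r\ge3$ and put $N:=3r^2$. Fix also positive integers $a_1,b_1,\dots,a_k,b_k$ and $A$, and nonnegative integers $e_1,\dots,e_N$. Set
\[
s:=\sum_{i=1}^k(a_i+b_i),\qquad e:=\sum_{j=1}^Ne_j,\qquad n:=2AN+s .
\]
We make two assumptions on these data.
\begin{enumerate}
\item[(W1)] No sum $a_i+b_i$ occurs in the list $a_1,b_1,\dots,a_k,b_k$. Entries in two different positions of this list add up to $a_i+b_i$ only if their values are $a_i$ and $b_i$.
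\item[(W2)] $A\ge10\,r^4(s+e+1)^2$.
\end{enumerate}

\begin{definition}
A \emph{model} for these data is a configuration of $n$ vectors in $\R^r$ that consists of
\begin{itemize}
\item $k$ \emph{light} axes, of types $\{a_i,b_i\}$, and
\item $N$ \emph{heavy} axes, of types $\{A+e_j,A-e_j\}$,
\end{itemize}
such that any $r$ axes, at most two of them light, span $\R^r$.
\end{definition}

Any $k$ distinct lines through the origin are the light axes of some model. To see this, add the heavy axes one at a time, each outside all proper subspaces spanned by earlier axes.

Let $g_i$ and $\gamma_j$ be the polynomials of the light and of the heavy types, and put
\[
p:=NA^2-\sum_je_j^2+\sum_ia_ib_i,\qquad
\Gamma:=\sum_{J\subseteq[N],\ |J|<r}\big(x^{r-|J|}-(-1)^{r-|J|}\big)\prod_{j\in J}\gamma_j .
\]
We will show that models are characterized by the following two properties of $L=L_B$.
\begin{enumerate}
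\item[(L1)] $L\equiv(-1)^r(px^2-1)\pmod{x^3}$.
\item[(L2)] $L=\Gamma+\binom N{r-2}\,y^{2A(r-2)+1}\sum_ig_i+{}$terms with exponent less than $2A(r-2)$.
\end{enumerate}

The next computation is used in both directions.

\begin{lemma}\label{lem:top}
Let $B$ consist of $N$ ``heavy'' axes of types $\{A+e_j',A-e_j'\}$, with $0\le e'_j\le A/4$, and of $s$ further ``light'' members. Assume that any $r-1$ heavy axes span a hyperplane that contains no other member. For a set $T$ of $r-2$ heavy axes, project the light members to the plane $\R^r/\lin T$, and let $G_T$ be the sum of the polynomials of the axes of this planar configuration. Then
\[
L_B=\Gamma'+y^{2A(r-2)+1}\sum_TG_T+\text{terms with exponent less than }2A(r-2),
\]
where $\Gamma'$ is defined like $\Gamma$, with the $e'_j$ in place of the $e_j$.
\end{lemma}

\begin{proof}
Let $S\subseteq B$ have rank less than $r$. Then $S$ meets at most $r-1$ heavy axes, and these are independent. If $S$ has no light members, it is therefore cyclic exactly if it meets both rays of every axis that it meets. These families contribute $\Gamma'$.

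If the light part $S_0$ of $S$ is nonempty, then $S$ meets at most $r-2$ heavy axes. The rank of $S$, and whether it is cyclic, depend only on $S_0$ and on the set $U$ of heavy rays that $S$ meets. Let $|\rho|$ be the number of members on the ray $\rho$. A pair $(S_0,U)$ that gives cyclic families of rank $j$ contributes
\[
\big(x^{r-j}-(-1)^{r-j}\big)\,x^{|S_0|}\prod_{\rho\in U}\big(y^{|\rho|}-1\big).
\]
We have $|\rho|\ge3A/4>r+s$. So an exponent of at least $2A(r-2)$ can arise only if $U$ consists of all rays of a set $T$ of $r-2$ axes, and then only from the leading term $y^{2A(r-2)}$ of the product over~$U$. No light member lies in $\lin T$, so in this case $j=r-1$, and the first factor is $y$. The condition on $S_0$ is that the nonnegative span of its image in $\R^r/\lin T$ is a line. The sum of $x^{|S_0|}$ over these $S_0$ is $G_T$.
\end{proof}

\begin{lemma}\label{lem:model}
Every model is a Gale diagram that satisfies $3m+1<2n$, \textup{(L1)}, and \textup{(L2)}.
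\end{lemma}

\begin{proof}
Every open halfspace contains a heavy ray, so a model is a Gale diagram. A hyperplane contains at most $r-1$ heavy axes. Hence $2m-n\le2A(r-1)+2e+s\le2Ar-1$. This gives $3(2m-n)+2<6Ar\le n$, which is the first claim.

A cyclic family of rank $j\ge1$ has at least $j+1$ members. Thus only $Z_0=1$ and $Z_1\equiv px^2$ contribute modulo $x^3$, and we get (L1). Distinct light axes stay distinct modulo $\lin T$. So $G_T=\sum_ig_i$ for every $T$, and Lemma~\ref{lem:top} gives (L2).
\end{proof}

\subsection{Recognizing a model}

\begin{proposition}\label{prop:decode}
Let $B$ be any Gale diagram with $n$ members in $\R^r$. If $L_B$ satisfies \textup{(L1)} and \textup{(L2)}, then $B$ is a model.
\end{proposition}

\begin{proof}
\emph{Step 1: Two numerical constraints.}
If $B$ has $z$ zero vectors, then $Z_0=y^z$, and so $L_B\equiv-(-1)^r(1+zx)$ modulo $x^2$. Thus $z=0$ by (L1). The coefficient of $x^2$ then shows that $B$ has exactly $p$ antipodal pairs.

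Write $M:=2A$. By (L2) we have $\deg L_B=(r-1)M+1$. The members that lie in the span of at most $r-1$ axes form a cyclic family of rank less than $r$. By \eqref{eq:degL}, such axes have total weight at most $(r-1)M$. Equality is possible only if they span a hyperplane that contains no other member.

Let $w_1\ge w_2\ge\cdots$ be the weights of the axes of $B$, followed by zeros. An axis of weight $w$ carries at most $w^2/4$ antipodal pairs. Therefore
\begin{equation}\label{eq:weights}
w_1+\dots+w_{r-1}\le(r-1)M,\qquad
\sum_iw_i\le NM+s,\qquad
\sum_iw_i^2\ge4p\ge NM^2-4e^2 .
\end{equation}

\emph{Step 2: There are $N$ axes of weight $M$.}
Put $u:=w_{r-1}=M-\delta$, so that $\delta\ge0$, and let $R:=\sum_{i\ge r}w_i(u-w_i)\ge0$. Since $w_1\le(r-1)M$ and $\sum_{i<r}(w_i-u)\le(r-1)\delta$, we have
\[
\sum_iw_i^2=u\sum_iw_i+\sum_{i<r}w_i(w_i-u)-R\le(M-\delta)(NM+s)+(r-1)^2M\delta-R .
\]
Now $N>(r-1)^2$ and $4e^2\le M$, so comparison with \eqref{eq:weights} yields
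\[
M\delta+R\le M(s+1).
\]
In particular $\delta\le s+1$ and $u\ge M/2$. It follows that
\[
\sum_{i\ge r}\min\{w_i,u-w_i\}\le\frac{2R}u\le4(s+1).
\]

Call an axis heavy if its weight exceeds $u/2$, and let $h\ge r-1$ be the number of heavy axes. The other axes have total weight at most $4(s+1)$. Each heavy weight lies between $M-5(s+1)$ and $M+(r-2)\delta$. So it has the form $M+\eta_i$ with $|\eta_i|\le c:=2r(s+1)$. From (W2) we get
\[
Nc^2+16(s+1)^2+4e^2<M\qquad\text{and}\qquad(N+1)(M-c)>NM+s .
\]
The second inequality shows that $h\le N$. The first one then gives
\[
NM^2\le\sum_iw_i^2+4e^2<hM^2+2M\sum_{i\le h}\eta_i+M .
\]
The $r-1$ largest $\eta_i$ have sum at most $0$, so $\sum_{i\le h}\eta_i\le0$. As all these numbers are integers, we conclude that $h=N$ and $\sum_{i\le N}\eta_i=0$. If some $\eta_i$ were nonzero, then the $r-1<N$ largest ones would have a positive sum. Hence all heavy axes have weight $M$.

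There remain $s$ members, which we call light. By Step~1, any $r-1$ heavy axes span a hyperplane that contains no other member.

\emph{Step 3: The types of the heavy axes.}
Write these types as $\{A+e_j',A-e_j'\}$ with $e_j'\ge0$. Counting antipodal pairs gives $\sum_j(e_j')^2\le e^2+s^2$. So $e_j'\le A/4$, and Lemma~\ref{lem:top} applies. It shows that the terms of $L_B$ with exponent greater than $2A(r-2)+1+A/2$ are
\[
\binom N{r-1}y^{2A(r-1)+1}-\binom{N-1}{r-2}y^{2A(r-2)+1}\sum_{j=1}^N\big(y^{A+e_j'}+y^{A-e_j'}\big).
\]
By (L2), the same holds with $e_j$ in place of $e'_j$. Thus $e_j'=e_j$ after renumbering, and $\Gamma'=\Gamma$.

\emph{Step 4: The light axes.}
Comparing Lemma~\ref{lem:top} with (L2) once more, we obtain
\begin{equation}\label{eq:GT}
\sum_TG_T=\binom N{r-2}\sum_{i=1}^kg_i .
\end{equation}
By Steps 1 and 3, the light members form exactly $\sum_ia_ib_i$ antipodal pairs. Each of these pairs stays antipodal modulo $\lin T$. The coefficient of $x^2$ in $G_T$ counts all pairs of light members that are antipodal modulo $\lin T$. So \eqref{eq:GT} shows that no projection creates a new antipodal pair.

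Consequently, the light members that project to one axis in $\R^r/\lin T$ are exactly the members of one axis of $B$. This has two implications. First, any $r$ axes of $B$, at most two of them light, span $\R^r$. Second, each $G_T$ is the sum of the polynomials of the light axes of $B$. Thus \eqref{eq:GT} becomes
\[
\sum_{\{a,b\}}\big(y^{a+b}-y^a-y^b+1\big)=\sum_{i=1}^k\big(y^{a_i+b_i}-y^{a_i}-y^{b_i}+1\big),
\]
where the left sum has one summand for each light axis of $B$.

Setting $y=0$ shows that there are $k$ light axes. By (W1), nothing cancels on the right, so the negative coefficients there add up to $-2k$. Hence nothing cancels on the left either. The two sides therefore have the same multiset of weights and the same multiset of ray sizes. By (W1) they have the same types. These types account for all $s$ light members, so $B$ is a model.
\end{proof}

Lemmas~\ref{lem:split} and~\ref{lem:model} and Proposition~\ref{prop:decode} combine to the following.

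\begin{corollary}\label{cor:model}
Let $B$ be a model, and let $B'$ be a Gale diagram of any polytope with the same $f$-vector as the polytope of $B$. Then $B'$ is a model for the same data, and $H_{B'}=H_B$.
\end{corollary}

\section{Polytopes that are determined by their \emph{f}-vectors}\label{sec:unique}

\subsection{Recovering the oriented matroid}

The \emph{oriented matroid} of a configuration is given by the set of sign vectors of its cells. It determines the cyclic subfamilies: $S$ is cyclic exactly if every functional that is nonnegative on $S$ vanishes on $S$. So the oriented matroid of a Gale diagram determines the face lattice of its polytope.

\begin{theorem}\label{thm:OM}
Let $D$ be a nonempty configuration of nonzero vectors in $\R^r$, with $r\ge3$. For every sufficiently large $d$ there is a $d$-polytope $P$ with $d+r+1$ vertices and with a Gale diagram $B\supseteq D$ such that the following holds. Every Gale diagram of a polytope with $f$-vector $f(P)$ has the same oriented matroid as $B$, up to relabelling. In particular, $P$ is $f$-unique.
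\end{theorem}

\begin{proof}
As light axes we take the $k$ distinct lines spanned by the members of $D$. Choose $q$ with $2^q\ge|D|$. Let the list $a_1,b_1,\dots,a_k,b_k$ be
\[
2^q,\ 2^{q+1},\ \dots,\ 2^{q+2k-2},\ 2^{q+2k-1}+t,\qquad\text{where }0\le t<2N .
\]
Distinct sublists have distinct sums, so (W1) holds. Put $e_j:=3^j(s+1)$. For every sufficiently large $d$ we can choose $t$ and $A$ such that (W2) holds and $2AN+s=d+r+1$. Let $B$ be a model for these data. Each light ray has at least $|D|$ members, so we can arrange that $D\subseteq B$.

All rays of a model for these data have different sizes, and we label them by their sizes. Let $\sigma$ be a cell of any such model. The number $n-n(\sigma)$ is the total size of the rays on which $\sigma$ is negative. Thus
\[
n-n(\sigma)=hA+(s+1)\sum_{j=1}^N\varepsilon_j3^j+\lambda .
\]
Here $\varepsilon_j$ is $+1$ if $\sigma$ is negative on the ray of size $A+e_j$, it is $-1$ if $\sigma$ is negative on the opposite ray, and it is $0$ otherwise. Furthermore, $h$ is the number of nonzero $\varepsilon_j$, and $\lambda\in[0,s]$ is the total size of the light rays on which $\sigma$ is negative.

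Since $A>2e+s$, the number $n(\sigma)$ determines $h$. Reduction modulo $s+1$ then gives $\lambda$, and with it the signs on the light axes. Finally, uniqueness of balanced ternary expansions gives the $\varepsilon_j$. So $n(\sigma)$ determines the sign vector of $\sigma$, by a rule that depends only on the data.

In particular, no two cells contribute to the same term in \eqref{eq:HL}. The exponents of $H_B$ therefore list the nonzero sign vectors, and the same is true for every model. Now Corollary~\ref{cor:model} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The polytope $Q':=Q\times[0,1]^4$ has $Q$ as a face. It has at least $\dim Q'+4$ facets, and it is not a pyramid. So a Gale diagram $D$ of its polar lies in some $\R^r$ with $r\ge3$, and has no zero vectors. Theorem~\ref{thm:OM} gives an $f$-unique $d$-polytope $P$ with an iterated vertex figure that is projectively equivalent to the polar of $Q'$. The polar of $P$ is also $f$-unique, and it has a face that is projectively equivalent to~$Q'$.
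\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:fields}
Let $\alpha$ be a real algebraic number. For every sufficiently large $d$ there is a vector $v\in\fset(\mathcal P^d)$ with $v_0=d+4$ such that, for every polytope with $f$-vector $v$, the field generated by the vertex coordinates contains $\alpha$.

In particular, for all sufficiently large $d$ the $f$-vectors of rational $d$-polytopes form a proper subset of $\fset(\mathcal P^d)$.
\end{corollary}

\begin{proof}
The von Staudt constructions \cite[Chap.~8]{OM} give a configuration $D$ in $\R^3$ with four coplanar members that have cross ratio $\alpha$ in every realization of its oriented matroid. (One encodes the minimal polynomial of $\alpha$, together with two rational numbers that isolate $\alpha$ from the other roots.) Apply Theorem~\ref{thm:OM} to $D$. A polytope with the resulting $f$-vector has a Gale diagram over its coordinate field. This diagram contains a realization of the oriented matroid of $D$, so the field contains~$\alpha$.
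\end{proof}

For the second statement it suffices to use Perles's nine-point configuration, which requires $\sqrt5$. The number $d+4$ is optimal, since every combinatorial type with at most $d+3$ vertices has a rational realization. For both facts see \cite[Chaps.~5 and~6]{Gr}.

\begin{corollary}\label{cor:homotopy}
For every nonempty finite simplicial complex $X$ there are $d$ and $v\in\fset(\mathcal P^d)$ with $v_0=d+4$ such that the space of projective equivalence classes of polytopes with $f$-vector $v$ is homotopy equivalent to~$X$.
\end{corollary}

\begin{proof}
By Mn\"ev's theorem~\cite{Mnev}, there is a simple oriented matroid of rank~$3$ whose space of realizations modulo $GL_3(\R)$ is homotopy equivalent to $X$. Let $D$ be a realization. In the proof of Theorem~\ref{thm:OM}, span each new heavy axis by a vector $b+\varepsilon b'+\varepsilon^2b''$, where $b,b',b''$ is a basis in $D$ and $\varepsilon>0$ is sufficiently small at that step. These are lexicographic extensions in general position. In every realization of the earlier vectors, the admissible positions for the new vector form a nonempty open convex cone. So the extensions preserve the homotopy type of the realization space \cite[Sect.~8.2]{OM}.

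Let $\mathcal M$ be the resulting oriented matroid on $k+N$ elements. The rays of a model are labelled by their sizes. So by Theorem~\ref{thm:OM}, Gale duality identifies the space in question with the space of realizations of $\mathcal M$ modulo $GL_3(\R)$ and positive rescalings. We can normalize the rescalings globally, by fixing four heavy elements as a projective frame and giving all other vectors length~$1$. Hence they contribute only a contractible direct factor.
\end{proof}

\section{Recognizing \emph{f}-vectors}\label{sec:complexity}

The class $\exists\R$ consists of the decision problems that reduce in polynomial time to the solvability over $\R$ of systems of polynomial equations and inequalities with integer coefficients. It contains $\mathrm{NP}$. The multiplicities used in Theorem~\ref{thm:OM} are exponential in $k$. For a polynomial reduction we choose them differently, and recover only the unoriented matroid.

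\begin{theorem}\label{thm:ER}
Given an integer vector $(f_0,\dots,f_{d-1})$ with $f_0=d+4$, where $d$ is part of the input, it is $\exists\R$-complete to decide whether it is the $f$-vector of a $d$-polytope.
\end{theorem}

\begin{proof}
\emph{Membership.}
Guess $d+4$ vectors in $\R^3$, together with the signs of their $3\times3$ determinants. From these signs one can list the cells and test the Gale diagram condition in polynomial time. One can also compute $H_B$, $Z_0$, and $Z_1$. Applying \eqref{eq:cells} inside each plane spanned by members gives $Z_2$. This yields $\Psi_P$.

\emph{The reduction.}
It is $\exists\R$-complete to decide whether a matroid of rank~$3$ is representable over~$\R$; see Kim, de Mesmay \& Miltzow~\cite{KMM}. Let $\mathcal M$ be such a matroid on $\{1,\dots,k\}$. We may assume that it is simple. Its flats of rank~$2$ are called \emph{lines}. For numbers $t_i$ and a set $F$, write $t(F):=\sum_{i\in F}t_i$.

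Choose distinct positive integers $t_1,\dots,t_k$, no three of them in arithmetic progression, such that
\begin{equation}\label{eq:generic}
t(F)+t_i\ne t(F')+t_{i'}\qquad\text{for all lines $F,F'$ of $\mathcal M$ and all $i\notin F$, $i'\in F'$.}
\end{equation}
These requirements say that polynomially many linear forms must not vanish. None of the forms is identically zero, since in \eqref{eq:generic} the variable $t_{i'}$ has coefficient $2$ on the right and at most $1$ on the left. Each form excludes at most one value of its last variable. So a greedy choice gives polynomially bounded~$t_i$.

Put $C:=2\sum_it_i+1$ and $a_i=b_i:=C+t_i$. A sum of $h$ of the $a_i$, none used more than twice, lies in the interval $[hC,(h+1)C)$. Hence (W1) holds, and \eqref{eq:generic} remains true with $a$ in place of $t$. Take $r=3$, $N=27$, all $e_j=0$, and the least $A$ that satisfies (W2). Then $n$ is polynomial in $k$. Let $\mathcal M^+$ arise from $\mathcal M$ by $N$ free extensions, and set $a_i:=A$ for the new elements. For every element put $g_i:=(y^{a_i}-1)^2$.

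For a line $F$ of $\mathcal M^+$ define
\begin{align*}
q_F&:=y^{a(F)}-\sum_{i\in F}y^{a_i}+|F|-1,\\
z_F&:=y^{2a(F)}-2\sum_{i\in F}y^{a(F)+a_i}+2|F|\,y^{a(F)}+\sum_{i\in F}g_i-1 .
\end{align*}
Summing over all lines and all elements of $\mathcal M^+$, put
\begin{equation}\label{eq:formal}
H:=-2y^{n/2}\Big(1+\sum_Fq_F\Big),\qquad
L:=x^3+1+(x^2-1)\sum_ig_i+y\sum_Fz_F .
\end{equation}

When applied to the matroid of the axes of a model $B$, these formulas give $H_B$ and $L_B$. Indeed, each line $F$ yields two cells of dimension~$1$, with $n(\sigma)=n/2+a(F)$. The cells of dimension~$2$ that vanish on the axis $i$ have $n(\sigma)=n/2+a_i$, and there are twice as many of them as lines through~$i$. By Euler's formula there are $2+2\sum_F(|F|-1)$ cells of dimension~$3$, each with $n(\sigma)=n/2$. Finally, \eqref{eq:cells} in the plane shows that $z_F$ is the polynomial $Z_2$ of any planar configuration that consists of axes of types $\{a_i,a_i\}$, $i\in F$.

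If $y^n+H+L$ has the form $x^3\sum_{i=-1}^df_ix^{d-i}$ with $d=n-4$, $f_{-1}=f_d=1$, and $f_0=n$, then the reduction outputs $(f_0,\dots,f_{d-1})$. Otherwise it outputs a fixed no-instance. This takes polynomial time. If $\mathcal M$ is representable, then there is a model with matroid $\mathcal M^+$, and the output is an $f$-vector.

\emph{Correctness.}
Conversely, suppose that the output is the $f$-vector of a polytope, with Gale diagram $B$. We have $m=\deg H=n/2+2A$, and hence $3m+1<2n$. All exponents of $H$ are at least $n-m$, while $\deg L=4A+1<n-m$. So Lemma~\ref{lem:split} gives $H_B=H$ and $L_B=L$.

By its interpretation above, each $z_F$ is divisible by $x^3$. Thus $L$ satisfies (L1). Every line that contains a new element has the form $F=\{i,i'\}$, and then $z_F=g_ig_{i'}$. All other $z_F$ have degree at most $s$. Thus $L$ satisfies (L2). By Proposition~\ref{prop:decode}, $B$ is a model.

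Let $\mathcal M'$ be the matroid of its light axes, which are labelled by their types. The lines through heavy axes have two elements, so their contributions to \eqref{eq:formal} are the same as for $\mathcal M^+$. Hence $\sum_Fq_F$ and $\sum_Fz_F$ are the same for $\mathcal M'$ as for $\mathcal M$. In the first sum, the exponents of size at least $2C$ give the multiset of the numbers $a(F)$. Each of these determines $|F|=\lfloor a(F)/C\rfloor$. In the second sum, the exponents of size at least $3C$ then give the multiset of the numbers $a(F)+a_i$ with $i\in F$.

Let $E$ be a line of $\mathcal M'$, and choose a line $F$ of $\mathcal M$ with $a(F)=a(E)$. For each $i\in E$ there are a line $F'$ of $\mathcal M$ and an element $i'\in F'$ with $a(F)+a_i=a(F')+a_{i'}$. By \eqref{eq:generic} this forces $i\in F$. So $E\subseteq F$, and therefore $E=F$. Every pair of elements lies on a line of $\mathcal M'$, so $\mathcal M'=\mathcal M$. Thus $\mathcal M$ is representable.
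\end{proof}

The same proof shows that the output is the $f$-vector of a rational polytope exactly if $\mathcal M$ is representable over~$\Q$. By Sturmfels~\cite{Sturmfels}, an algorithm that recognizes the $f$-vectors of rational polytopes would therefore solve Hilbert's tenth problem over~$\Q$.

\section{Approximate additivity in every dimension}\label{sec:additive}

From now on $d\ge3$ is fixed, and $|P|$ denotes the number of all faces of $P$. We follow the strategy of \cite[Sect.~6]{Zadd}: find a small facet, modify the polytope there, and glue. For $d>4$, all facets of a polytope and of its polar may contain more than half of the vertices \cite[Example~6.9]{Zadd}. So we measure a facet by its number of faces instead.

\subsection{Small facets}

\begin{lemma}\label{lem:small}
For every $\varepsilon>0$, each $d$-polytope $P$ with sufficiently many faces has a facet $F$ with $|F|\le\varepsilon|P|$.
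\end{lemma}

\begin{proof}
By polarity, it suffices to find a vertex that lies in at most $\varepsilon|P|$ faces. Let $n=f_0(P)$, which tends to infinity with $|P|$. Put $\delta:=\varepsilon/2$, and call a face \emph{big} if it has at least $\delta n$ vertices. We assume $\delta n>2$.

Let $F$ be a big face, with $\varphi$ vertices. Call a facet of $F$ \emph{sparse} if it misses at least $\varphi/(2d)$ vertices of $F$. Starting from $F$, intersect with the non-sparse facets of $F$ one at a time, skipping those that do not make the intersection smaller. Each step lowers the dimension and removes fewer than $\varphi/(2d)$ vertices. So the process stops after fewer than $d$ steps, at a face $E$ with at least $\varphi/2$ vertices.

Each facet of $E$ has the form $E\cap G$, where $G$ is a facet of $F$ that does not contain $E$ and hence is sparse. A polytope with $q$ facets has at most $2^q$ vertices. Therefore $F$ has at least $\log_2(\delta n/2)$ sparse facets.

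On the other hand, two distinct faces that have $G$ as a facet share no vertex outside $G$. So each face $G$ is a sparse facet of at most $2d/\delta$ big faces. The number of big faces is thus at most
\[
\frac{2d\,|P|}{\delta\log_2(\delta n/2)},
\]
which is at most $\delta|P|$ for large $n$. Hence on average a vertex lies in at most $\delta|P|+\delta|P|=\varepsilon|P|$ faces.
\end{proof}

\subsection{Modification and glueing}

\begin{lemma}\label{lem:modify}
For every $d$-polytope $P$ there is a $d$-polytope $P'$ with at least two simplex facets such that $|f(P')-f(P)|=o(|P|)$ as $|P|\to\infty$.
\end{lemma}

\begin{proof}
Let $F_0$ be a facet with the fewest faces, and choose faces $F_0\supset F_1\supset\dots\supset F_{d-2}$ with $\dim F_j=d-1-j$. Stacking a flat pyramid onto a facet $G$ changes the $f$-vector by at most $|G|$. Stack onto $F_0$. This creates a facet that is a pyramid over $F_1$; stack onto that facet, and continue. After $j$ steps we have a facet that is a $j$-fold pyramid over $F_j$, with at most $2^j|F_0|$ faces. For $j=d-2$ this is a simplex, and one more step creates $d$ simplex facets. The total change is at most $2^d|F_0|$, which is $o(|P|)$ by Lemma~\ref{lem:small}.
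\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Let $o_d:=(f(\Delta_{d-1}),2)$, and put
\[
\Sigma:=\{f(P)-o_d:\ P\text{ is a $d$-polytope with at least two simplex facets}\}.
\]
This set lies in the lattice $\Lambda:=\{v\in\Z^d:\sum_i(-1)^iv_i=0\}$. We use two results of Ziegler. First, $\Sigma$ is closed under addition, by glueing in simplex facets \cite[Prop.~5.4]{Zadd}. Second, consider the simplex and the iterated pyramids over bipyramids over simplices. The differences of their $f$-vectors generate $\Lambda$ \cite[proof of Thm.~3.2]{Zadd}. All these polytopes have at least two simplex facets, so $\Sigma$ generates $\Lambda$ as a group.

Let $C_d$ be the closed convex cone spanned by $\Sigma$. It has dimension $d-1$. By Lemma~\ref{lem:modify}, it contains every limit direction. The same lemma and the additivity of $\Sigma$ give the assertion about $v+w$.

For (ii) we use a standard argument on semigroups of lattice points. By compactness, $K\setminus\{0\}$ lies in the relative interior of a cone $C'$ spanned by finitely many elements $v_1,\dots,v_q\in\Sigma$. We may assume that these generate $\Lambda$. Each point of $C'\cap\Lambda$ is a nonnegative integer combination of the $v_i$, plus one of the finitely many lattice points in $\sum_i[0,1]v_i$. Write each of the latter as an integer combination of the $v_i$, and choose a positive integer $T$ such that all coefficients that occur exceed $-T$. With $z:=T\sum_iv_i$ we get $z+(C'\cap\Lambda)\subseteq\Sigma$.

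If $v\in K\cap\Z^d$ is sufficiently long, then $v+f(\Delta_d)-o_d-z$ lies in $C'\cap\Lambda$. So $f(\Delta_d)+v$ is an $f$-vector, which proves (ii). It follows that every unit vector in the relative interior of $C_d$ is a limit direction. The set of limit directions is closed, so (i) holds as well.
\end{proof}

\subsection{Dimension 4?}

Our results leave the main questions about $4$-polytopes open. We do not determine the cone $C_4$, and in particular we do not decide whether fatness is bounded. Ziegler \cite[Conj.~5.8]{Zadd} conjectured that $v+w-(1,0,0,1)$ is an $f$-vector whenever $v$ and $w$ are. Theorem~\ref{thm:cone}(ii) confirms this, and its analogue in every dimension, only for large sums whose direction stays away from the boundary of $C_d$. Also, our error term $o(|v+w|)$ refers to the largest face number, while the approximate semigroups of \cite{Zadd} require an error that is small compared to the least one.

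Finally, the proof of Corollary~\ref{cor:fields} needs very large $d$. The least dimension in which some $f$-vector requires irrational coordinates is now known to be finite. We do not know whether it is~$4$.

\end{document}
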